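\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ple}{\preccurlyeq}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Squarefree polynomial discriminants in large degree}
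\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\geq10^4$, we count the monic integer polynomials of degree $n$ and height less than $X$ that have squarefree discriminant, or that define a maximal order, with relative error $O(X^{-(n-1)+\epsilon})$. The published power savings are smaller than $1$ in every degree. We also show that the densities found by Bhargava, Shankar, and Wang remain valid when the degree grows like a small power of the height. Both results follow from a tail estimate of the expected order of magnitude, valid for moduli up to a power of the discriminant that does not depend on the degree.
\end{abstract}

\section{Introduction}

This article is concerned with how accurately one can count polynomials having squarefree discriminant. For $f(x)=x^n+a_1x^{n-1}+\cdots+a_n$, put $H(f)=\max|a_i|^{1/i}$, and let $\V(X)$ be the set of such $f\in\Z[x]$ with $H(f)<X$. Writing $N=n(n+1)/2$, we have $\#\V(X)=2^nX^N(1+O(1/X))$. Call $f$ \emph{maximal} if its discriminant $\Delta(f)$ is nonzero and $\Z[x]/(f)$ is the maximal order of $\Q[x]/(f)$.

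Let $\lambda_n(p)$ be the density of monic $f$ of degree $n$ over $\Z_p$ with $p^2\nmid\Delta(f)$, and let $\lambda_n=\prod_p\lambda_n(p)$. Yamamura's formula \cite[(1)]{BSW} shows that $\lambda_n(p)=1+O(p^{-2})$ uniformly in $n$. The corresponding local density for maximality is $1-p^{-2}$, by a result of Lenstra. Bhargava, Shankar, and Wang \cite{BSW} proved that the two properties have densities $\lambda_n>0$ and $\zeta(2)^{-1}$, with an error of $O(X^{N-1/5+\epsilon})$ in the counts. In \cite{BSW2} they replaced $1/5$ by $1-4^{-\lfloor(n-1)/2\rfloor}$; see \cite{And} for related work. These errors come from the bounds for discriminants with a large square factor, so smoothing the count does not reduce them. We prove:

\begin{theorem}\label{smooth}
Let $n\geq10^4$, let $w$ be a smooth compactly supported function on $\R^n$, and put $w_X(f)=w(a_1/X,\ldots,a_n/X^n)$. Then
\begin{align*}
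\sum_{\Delta(f)\ \mathrm{squarefree}}w_X(f)&=\lambda_nX^N\int w+O_{n,w,\epsilon}(X^{N-(n-1)+\epsilon}),\\
\sum_{f\ \mathrm{maximal}}w_X(f)&=\zeta(2)^{-1}X^N\int w+O_{n,w,\epsilon}(X^{N-(n-1)+\epsilon}).
\end{align*}
\end{theorem}

Up to $X^\epsilon$, the error is the number of reducible polynomials in $\V(X)$. The unweighted count has jumps of size $X^{N-1}$, but it can be given to the same accuracy with a main term that follows these jumps. For $a=(a_1,\ldots,a_{n-2})$, let $\fS(a)$ be the product over all $p$ of the density of the pairs $(a_{n-1},a_n)\in\Z_p^2$ for which $p^2\nmid\Delta(f)$.

\begin{theorem}\label{sharp}
For $n\geq10^4$, we have
\[
\#\{f\in\V(X):\Delta(f)\text{ squarefree}\}=4X^{2n-1}\sum_{a:\ |a_i|<X^i}\fS(a)+O_{n,\epsilon}(X^{N-(n-1)+\epsilon}).
\]
The same holds for maximal polynomials, with $\fS(a)$ defined by the local densities for maximality. In neither case can the exponent $N-(n-1)$ be lowered.
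\end{theorem}

It is observed in \cite{BSW} that $\lambda_n\to\lambda\approx30.7056\%$ as $n\to\infty$. There the height must tend to infinity first. Our next theorem lets the degree and the height grow together.

\begin{theorem}\label{uniform}
There is an absolute constant $c>0$ such that, for $2\leq n\leq X^c$, the proportion of $f\in\V(X)$ with squarefree discriminant is $\lambda_n+O(1/\log X)$, and the proportion that are maximal is $\zeta(2)^{-1}+O(1/\log X)$. The implied constants are absolute.
\end{theorem}

We now describe the method. For squarefree $m$, let $\W_m$ be the set of $f$ lying in the ideal $(m,x-r)^2$ for some $r\in\Z$; this means that $m^2\mid f(r)$ and $m\mid f'(r)$. By \cite[Proposition~2.2]{BSW}, it contains every $f$ whose discriminant is \emph{weakly} divisible by $p^2$ for all $p\mid m$. Weak divisibility is the main obstacle. For strong divisibility, Patil \cite{Patil} has already obtained a saving of $X^{n-1}$ from the Ekedahl sieve \cite{Ek,geo}. Our key estimate is the following.

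\begin{theorem}\label{tail}
There is an absolute constant $C$ such that, if $n\geq10^4$, $X\geq n^C$, and $1\leq M\leq X^{n^2/4000}$, then
\[
\#\bigcup_{\substack{m>M\\ m\ \mathrm{squarefree}}}\{f\in\V(X)\cap\W_m:f\text{ irreducible}\}\ll\frac{\#\V(X)}{M},
\]
with an absolute implied constant.
\end{theorem}

For fixed $n$ this is sharp up to a factor $\log X$ (Remark~\ref{lower}). The estimates of \cite{BSW,BSW2} give a bound of this strength, up to $X^\epsilon$, only in ranges with $M<X$.

In \cite{BSW}, one lifts $f$ to a symmetric matrix. We instead regard $f$ as a curve with a node at $(p,x-r)$, and pass the smallest possible curve $g$ through the node, as in the classical theory of adjoints. Modulo $g$, the polynomial $f$ has divisor $\fp^2\fq$, where $\fp$ is the node. Thus $g$ and $\fq$ determine the class of $\fp$ up to $2$-torsion. We bound this torsion on average over $g$, using Wood's parametrization by pairs of symmetric matrices \cite{Wood2}, which was applied to class groups of binary forms by Ho, Shankar, and Varma \cite{HSV}. This succeeds unless $g$ is nearly as large as $f$. In that event, duality shows that $\Q[x]/(f)$ is spanned by small algebraic integers. We then count $f$ by the mixed traces of Ellenberg and Venkatesh \cite{EV}, in the form developed by Lemke Oliver and Thorne \cite{LT}.

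We expect Theorems~\ref{smooth} and~\ref{sharp} to hold in every degree, and the bound of Theorem~\ref{tail} to hold for all $M$ up to a factor $O_{n,\epsilon}(X^\epsilon)$. We do not prove either statement. The constants $10^4$ and $4000$ have not been optimized, but the method does require large degree.

Section~2 treats moduli up to $X^{n^2/1600}$. Section~3 treats larger primes and completes the proof of Theorem~\ref{tail}. In Section~4 we carry out a sieve of level $X^{n-1}$ to obtain Theorems~\ref{smooth} and~\ref{sharp}, and in Section~5 we deduce Theorem~\ref{uniform}.

\section{A uniformity estimate for moderate moduli}

In Sections~2 and~3 we assume that $n\geq10^4$ and $X\geq n^C$, and all implied constants are absolute. We choose $C$ last, so that a factor $(n\log X)^{O(1)}$ is smaller than any fixed power of $X$ that we need. The letter $m$ always denotes a squarefree integer. In this section we prove:

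\begin{proposition}\label{moderate}
For $M\geq1$, the number of irreducible $f\in\V(X)$ lying in $\W_m$ for some $M<m\leq X^{n^2/1600}$ is $O(2^nX^N/M)$.
\end{proposition}

\subsection{Sizes of polynomials}

For $h=\sum h_ix^i=h_d\prod(x-\eta_i)\in\C[x]$ of degree $d$, put
\[
\|h\|=\max|h_i|X^i,\qquad \MM(h)=|h_d|\prod\max(X,|\eta_i|).
\]
Thus $\|f\|=X^n$ for $f\in\V(X)$. The quantity $\MM(h)$ is the Mahler measure of $h(Xx)$. It is multiplicative, and is at least $X^d$ for nonzero integral $h$. We have
\begin{equation}\label{mahler}
2^{-d}\|h\|\leq\MM(h)\leq(d+1)\|h\|,\qquad \MM(h')\leq d\,\MM(h)/X,
\end{equation}
the last inequality being Mahler's \cite{Mahler}. Dividing by one linear factor at a time, from the top coefficient if $|\eta|\leq X$ and from the bottom otherwise, gives
\begin{equation}\label{divide}
\|h\|\leq n^{\deg g}\|gh\|/\MM(g)\qquad(\deg gh\leq n).
\end{equation}
For $t\geq0$, let $v(t)=\prod_{0\leq i\leq t}X^{t-i}$, so that
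\[
X^{t(t+1)/2}\leq v(t)\leq X^{(t+1/2)^2/2}.
\]
At most $3^{t+1}v(t)$ integer polynomials have norm at most $X^t$. By the pigeonhole principle, an ideal of index $m$ in $\Z[x]$ contains more than $v(t)/m$ of them.

\subsection{Balanced ideals}

Call $(m,r)$ \emph{balanced} if $\gcd(m,g(r))\leq\MM(g)^{n/4}$ for all nonzero $g\in\Z[x]$.

\begin{lemma}\label{balanced}
Let $(m,r)$ be balanced with $m\leq X^{n^2/1600}$, and put $k=\lceil0.8n\rceil$. The lattice $\Lambda$ of polynomials of degree less than $k$ in $(m,x-r)^2$ contains $k$ independent elements of norm at most $X^{0.9n}$. Consequently, for $B\geq X^{0.95n}$, every coset of $\Lambda$ has $\asymp m^{-3}\prod_{0\leq i<k}(2B/X^i)$ points of norm less than $B$.
\end{lemma}

\begin{proof}
Choose a nonzero $g\in(m,x-r)$ with $\MM(g)$ minimal. As $v(n/28)>m$, we have $\MM(g)\leq X^{n/27}$, so every divisor of $g$ has norm at most $X^{0.04n}$. Since $m$ is squarefree, $g$ has no repeated factor.

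Let $g_i$ be a nonconstant irreducible factor of $g$, and write $\MM(g_i)=X^e$, so that $1\leq e\leq n/27$. Put $t=0.3n$. By \eqref{divide}, the number of multiples of $g_i$ of norm at most $X^t$ is at most
\[
3^{t+1}v(t-0.99e)\leq X^{-0.27ne}v(t).
\]
On the other hand, $m_i=\gcd(m,g_i(r))\leq X^{ne/4}$. Hence some $h_i\in(m_i,x-r)$ of norm at most $X^t$ is not divisible by $g_i$.

The polynomial $h=\sum h_ig/g_i$ lies in $(m,x-r)$ and is coprime to $g$ in $\Q[x]$. Moreover $\|g^2\|\leq X^{0.09n}$ and $\|h^2\|\leq X^{0.69n}$. The required elements are $x^ig^2$ for $0\leq i<k-\deg g^2$, and $x^ih^2$ for $0\leq i<\deg g^2$. The last assertion follows because $\Lambda$ has index $m^3$ and a fundamental domain of diameter at most $kX^{0.9n}$.
\end{proof}

\subsection{Proof of Proposition~\ref{moderate}}

Given $(m,r)$, choose a nonzero $G\in\Z[x]$ maximizing $\gcd(m,G(r))/\MM(G)^{n/4}$. Put $m_1=\gcd(m,G(r))$ and $m_0=m/m_1$. By maximality, $G$ is primitive and squarefree, $m_1\geq\MM(G)^{n/4}$, and $(m_0,r)$ is balanced.

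If $G=\pm1$, Lemma~\ref{balanced} gives $O(2^nX^N/m^3)$ elements of $\V(X)$ in $(m,x-r)^2$. The sum over $r$ and $m>M$ is $O(2^nX^N/M)$.

Otherwise, write $\MM(G)=X^e$ and $m_1=X^{nu/4}$, where $1\leq e\leq u\leq n/400$. We first count the residues of $f$ modulo $G^2$. Factor $m_1=\prod d_g$ over the irreducible factors $g$ of $G$, with $d_g\mid g(r)$. Fix $g$, with degree $j$ and root $\eta$, and let $K=\Q(\eta)$. The norm of $\fj=\OO_K+\eta\OO_K$ is the reciprocal of the absolute value of the leading coefficient of $g$. Above each $p\mid d_g$ there is a prime at which $\eta$ is integral and congruent to $r$. The product $\fa$ of these primes has norm at least $d_g$, and
\[
0\neq f(\eta)\in\fa^2\fj^n,\qquad f'(\eta)\in\fa\fj^n.
\]
At an embedding $\sigma$, both numbers are bounded by $B_\sigma=(n+1)\max(X,|\sigma\eta|)^n$. A fractional ideal $\mathfrak b$ with $\Nm\mathfrak b\leq\prod B_\sigma$ has at most $3^j\prod B_\sigma/\Nm\mathfrak b$ elements in this box, by packing, since nonzero differences have norm at least $\Nm\mathfrak b$. As $f(\eta)\neq0$, this applies to both ideals. Multiplying over $g$, we find at most $n^{O(e)}X^{2ne}/m_1^3$ residues modulo $G^2$.

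Two of our polynomials with the same residue differ by $G^2h$, where $h\in(m_0,x-r)^2$ and, by \eqref{divide}, $\|h\|<X^{n-1.999e}$. Lemma~\ref{balanced} leaves $O(3^nv(n-1.999e)/m_0^3)$ choices for $h$. Since $2e^2\leq ne/200$, the pair $(m,r)$ accounts for at most
\[
X^{N+ne/100}/m^3\leq X^Nm_1^{0.04}/m^3
\]
irreducible polynomials.

For given $m_1$ there are at most $X^{2u^2}\leq m_1^{0.02}$ possible $G$. The number of roots of each modulo $m_1$ is at most
\[
\prod_{p\mid m_1}\min(p,u)\leq m_1^{1/2}\prod_{p\leq u^2}p^{1/2}\leq2^{u^2}m_1^{1/2}\leq m_1^{0.51}.
\]
So the pairs with $G\neq\pm1$ contribute at most $X^N\sum_{m_0m_1>M}m_0^{-2}m_1^{-2.43}\ll X^N/M$. \qed

\section{A uniformity estimate for large primes}

Write $A\ple B$ if $A\leq(n\log X)^{O(n^2)}B$. By the choice of $C$, this implies $A\leq X^{n^2/10^5}B$. Our goal is:

\begin{proposition}\label{large}
The number of irreducible $f\in\V(X)$ lying in $\W_p$ for some prime $p>X^{n^2/1600}$ is at most $X^{N-n^2/4000}$.
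\end{proposition}

\subsection{The adjoint polynomial}

Throughout this section, $(f,\fm)$ denotes a pair with $f\in\V(X)$ irreducible, $\fm=(p,x-r)$, $p>X^{n^2/1600}$, and $f\in\fm^2$. Since $p^2\mid\Delta(f)$, we have $p\leq X^{n^2}$.

Choose a nonzero $g\in\fm$ with $\MM(g)=X^e$ minimal, and call it the \emph{adjoint} of $\fm$. As $f'\in\fm$, we have $X^e<X^n<p$. Since $\fm$ is prime, $g$ is primitive and irreducible, with $1\leq\deg g\leq e<n$. By \eqref{mahler}, $g'\notin\fm$, so $r$ is a simple root of $g$ modulo $p$. Also,
\begin{equation}\label{gap}
\|h\|\geq X^e/n\qquad\text{for all nonzero }h\in\fm\text{ of degree less than }n.
\end{equation}
The pigeonhole principle therefore gives
\begin{equation}\label{plarge}
p>v(e-1/4)\geq X^{e^2/2}.
\end{equation}

\subsection{Large adjoints and mixed traces}

\begin{lemma}\label{traces}
The number of $f$ occurring in a pair with $e\geq0.9645n$ is $\ple X^{N-n^2/1000}$.
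\end{lemma}

\begin{proof}
Let $\theta$ be a root of $f$ and $K=\Q(\theta)$. Write $f=(x-r)^2A(x)+pb(x-r)+p^2c$ with $A\in\Z[x]$ and $b,c\in\Z$. Then $\xi=pc/(r-\theta)$ satisfies $\xi^2-b\xi+cA(\theta)=0$, so $\xi\in\OO_K$. For nonzero $\omega$ in the trace dual of $\OO_K$, put
\[
h(x)=\sum_\sigma\sigma(\omega)\frac{f(x)}{x-\sigma\theta}\in\Z[x].
\]
This polynomial is nonzero, and it lies in $\fm$ because $h(r)=p\Tr(\omega\xi)$. By \eqref{divide} and \eqref{gap}, $\max|\sigma\omega|\geq n^{-3}X^{e-n+1}$. The last successive minimum of a Euclidean lattice of rank $n$, times the first minimum of its dual, is at most $n$ \cite{Ban}. Hence $\OO_K$ has independent elements $\beta_1,\ldots,\beta_n$ whose conjugates are at most $n^{O(1)}X^{n-1-e}$ in absolute value.

Let $s=\lceil n/4\rceil$, and consider the map on $\C^{2n}$ given by
\[
T(x_1,y_1,\ldots,x_n,y_n)=\Bigl(\sum_ix_i^ay_i^b\Bigr)_{0\leq a\leq s,\ 0\leq b\leq7}.
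\]
Take the $x_i$ to be the conjugates of $\theta$. Suppose that $y_i\in\{1,2,3,4\}$, with each value used at most $s$ times. Let $L_1,\ldots,L_4$ be the cubic Lagrange polynomials for these values, and let $\Pi(y)=\prod_{l=1}^4(y-l)$. The polynomial
\[
\sum_{l=1}^4L_l(y)\bigl(A_l(x)+\Pi(y)B_l(x)\bigr),\qquad\deg A_l,\ \deg B_l\leq s,
\]
can be given arbitrary gradients at the $n$ points $(x_i,y_i)$: first choose the $A_l'$, and then the $B_l$. So the differential of $T$ is injective there.

With the $x_i$ fixed, some maximal minor of the differential is therefore a nonzero polynomial in the $y_i$, of degree at most $14n$. It is nonzero at the conjugates of some $\beta=\sum c_i\beta_i$ with integers $0\leq c_i\leq14n$. These conjugates are at most $X^{0.0355n}$, and those of $\theta$ are at most $2X$. Thus the number of possible integer vectors $(\Tr\theta^a\beta^b)_{a,b}$ is
\[
\ple X^{4s(s+1)+28(s+1)\cdot0.0355n}\leq X^{(n+7)(1.994n+3)/4}\leq X^{0.499n^2}.
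\]
The conjugates of $(\theta,\beta)$ form an isolated point of the corresponding fibre of $T$. By B\'ezout's inequality, a fibre has at most $n^{2n}$ isolated points.
\end{proof}

\subsection{Counting $2$-torsion classes}

Let $G=G_0x^d+\cdots+G_d\in\Z[x]$ be primitive and separable, and let $\eta$ be the image of $x$ in $\Q[x]/(G)$. We use the following facts; see \cite{Simon,Wood1}. The elements $1$ and $G_0\eta^k+\cdots+G_{k-1}\eta$, for $1\leq k<d$, span an order $R_G$ of discriminant $\Delta(G)$. Its spectrum is the subscheme of $\mathbb P^1_\Z$ cut out by the homogenization of $G$. The fractional ideal $\fj=R_G+\eta R_G$ is invertible of norm $1/|G_0|$, and the trace dual of $R_G$ is $G'(\eta)^{-1}\fj^{d-2}$.

\begin{lemma}\label{torsion}
Let $1\leq j<n$ and $X\leq E\leq2X^n$. Summing over primitive irreducible $g$ of degree $j$ with $\MM(g)\leq E$, we have
\[
\sum_g\#\Pic(R_g)[2]\ple E^{j+2}X^{1-j(j+1)/2}.
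\]
\end{lemma}

\begin{proof}
We show, for odd $d\leq n$ and $X\leq D\leq2X^{n+1}$, that
\begin{equation}\label{odd}
\sum_G\#\Pic(R_G)[2]\ple D^{d+1}X^{-d(d+1)/2},
\end{equation}
where $G$ is primitive and separable of degree $d$ with $\MM(G)\leq D$. This suffices for odd $j$. For even $j$, take $G=xg$ and $D=XE$. The map $\Pic(R_{xg})\to\Pic(R_g)$ is onto, since every class has a representative coprime to $g(0)$. Both groups are finite, so the first has at least as much $2$-torsion as the second.

Let $\fa$ be invertible with $\fa^2=\delta R_G$, and put $J=\fa\fj^{(d-3)/2}$. The symmetric forms
\[
A(u,u')=\Tr\frac{uu'}{\delta G'(\eta)},\qquad B(u,u')=A(u,\eta u')
\]
are integral on $J$. Taking norms gives $|\det A|=|G_0|$, so $\det(xA-B)=\pm G$. The Gram matrices of $A$ and $B$ in any basis determine $\pm G$ and the module $J$, hence the class of $\fa$. A given pair of matrices arises from at most $2^d$ bases of $J$, because an automorphism of $(J,A,B)$ is multiplication by a square root of $1$.

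The positive definite form
\[
Q(u)=\sum_\sigma|\sigma u|^2\,\frac{\max(X,|\sigma\eta|)}{|\sigma(\delta G'(\eta))|}
\]
has determinant $\MM(G)$ on $J$. Both $X|A(u,u')|$ and $|B(u,u')|$ are at most $\sqrt{Q(u)Q(u')}$. By Minkowski's second theorem, there are a basis $u_1,\ldots,u_d$ and powers of two $l_1\leq\cdots\leq l_d$ with
\[
Q(u_i)\leq l_i^2,\qquad\prod l_i\leq n^{O(n)}D^{1/2}.
\]
Replace $u_k$ by $u_k+\sum_{i<k}c_{ik}u_i$, with integers $0\leq c_{ik}\leq l_k/l_i$. This produces at least $\prod_{i<k}l_k/l_i$ bases in which
\[
|A_{ik}|\leq\alpha_{ik}:=d^2l_il_k/X,\qquad|B_{ik}|\leq\beta_{ik}:=d^2l_il_k.
\]

We claim that
\begin{equation}\label{anti}
\alpha_{i,d+1-i}\geq1\quad(1\leq i\leq d),\qquad\beta_{i,d-i}\geq1\quad(1\leq i<d).
\end{equation}
If the first inequality failed, $A$ would have an $i\times(d+1-i)$ block of zeros and be singular. If the second failed, say with $i\leq d-i$, both matrices would vanish on the top left $i\times(d-i)$ block. Then $G$ would be divisible by the square of a polynomial of degree $i$. This proves the claim. Together with the bound for $\prod l_i$, it shows that $l_{(d+1)/2}$ and all the ratios $l_{k+1}/l_k$ lie between $1$ and $X^{O(n)}$. So there are $\ple1$ possible tuples $(l_i)$, and we fix one.

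The number of pairs of matrices is $\ple\prod_{i\leq k}\max(1,\alpha_{ik})\max(1,\beta_{ik})$. For $i\leq k$, \eqref{anti} gives
\[
\max(1,\alpha_{ik})\leq\alpha_{ik}\frac{l_{d+1-i}}{l_k}\quad(i+k\leq d),\qquad
\max(1,\beta_{ik})\leq\beta_{ik}\frac{l_{d-k}}{l_i}\quad(i+k<d),
\]
and all other $\alpha_{ik}$ and $\beta_{ik}$ are at least $1$. The index pairs $(k,d+1-i)$ have sum greater than $d$, while the pairs $(i,d-k)$ have sum at most $d$. So no pair occurs twice, and the product of the extra factors is at most $\prod_{i<k}l_k/l_i$. Dividing by the number of bases, we bound the left side of \eqref{odd} by
\[
\ple\prod_{i\leq k}\alpha_{ik}\beta_{ik}\ple D^{d+1}X^{-d(d+1)/2}.\qedhere
\]
\end{proof}

\subsection{Counting residues modulo the adjoint}

\begin{lemma}\label{residues}
Fix $g$ of degree $j$, with root $\eta$, and put $E=\MM(g)$. As $(f,\fm)$ ranges over the pairs with adjoint $g$ and $P\leq p<2P$, the number of values of $(f(\eta),\fm)$ is
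\[
\ple\#\Pic(R_g)[2]\cdot E^{n-j+1}X^{j(j-1)/2}/P.
\]
\end{lemma}

\begin{proof}
Put $R=R_g$ and $K=\Q(\eta)$. Since $p>E$, we have $R\otimes\Z_p=\Z_p[\eta]$. As $r$ is a simple root of $g$ modulo $p$, the ideal $\fm$ corresponds to an invertible prime $\fp$ of $R$ of norm $p$. Then
\begin{equation}\label{factor}
f(\eta)R=\fj^n\fp^2\fq,\qquad\Nm\fq=|\Res(f,g)|/p^2,
\end{equation}
with $\fq$ integral and invertible.

\medskip\noindent\emph{Step 1: ideals of bounded norm.}
An invertible ideal of $R_\ell=R\otimes\Z_\ell$ is principal. If it has index $k$, its generators form a set of measure $\mathrm{vol}(R_\ell^\times)/k$. These sets are disjoint, so the sum of $1/k$ over all such ideals is at most $\mathrm{vol}(R_\ell^\times)^{-1}\leq(1-1/\ell)^{-j}$. Hence, for $0<U\leq X^{O(n^2)}$, the number of invertible integral ideals of $R$ of norm at most $U$ is at most
\[
U\prod_{\ell\leq U}(1-1/\ell)^{-j}\ple U.
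\]

\medskip\noindent\emph{Step 2: archimedean cells.}
Choose $c\in[0,1]$ at distance at least $1/(2n)$ from every conjugate of $\eta/X$, and put $\tau=(\eta/X-c)^{-1}\in K_\R=K\otimes\R$. For $\gamma\in K_\R$, let $|\gamma|$ be the operator norm of multiplication by $\gamma$, with respect to the supremum norm in the basis $1,\tau,\ldots,\tau^{j-1}$. This norm is submultiplicative and bounds the coordinates of $\gamma$.

For $k\leq2n$, the remainder of $t^k$ modulo a monic polynomial of degree $j$ with roots of size at most $2n$ has coefficients of size at most $n^{O(n)}$. So $|\tau^k|\leq n^{O(n)}$ for $k\leq n$. The element $F=f(\eta)\tau^n/X^n$ is a polynomial in $\tau$ of degree at most $n$ with coefficients of size at most $2^{O(n)}$. Thus
\[
|F|\leq n^{O(n)},\qquad|\Nm F|=\frac{|\Res(f,g)|}{|g(cX)|^n}\geq\frac{p^2\Nm\fq}{(2^jE)^n}.
\]
We may therefore restrict to one of $\ple1$ ranges $\nu\leq|\Nm F|<2\nu$. By Step~1, there are then $\ple\nu E^n/P^2$ possible $\fq$.

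Let $\mathcal B$ be the unit ball of $K_\R$. The sets $F(1+\mathcal B/30)$ have volume at least $30^{-j}\nu\,\mathrm{vol}(\mathcal B)$ and lie in $n^{O(n)}\mathcal B$. A maximal disjoint family of them has $\ple1/\nu$ members. Assigning to each $F$ a member that its set meets, we divide the $F$ into cells within which $|F/F_1-1|\leq1/2$ for any two elements. Altogether there are $\ple E^n/P^2$ choices for $\fq$ and the cell. Fix both.

\medskip\noindent\emph{Step 3: square roots.}
By \eqref{factor}, $\fp$ lies in one of at most $\#\Pic(R)[2]$ classes. Fix the class, and a reference pair $(F_1,\fp_1)$ in it. Then $\fp=\gamma\fp_1$ and $F=u\gamma^2F_1$, with $\gamma\in K^\times$ and with $u$ in a fixed set of at most $2^j$ representatives for $R^\times/R^{\times2}$. After fixing $u$ and changing the reference pair, we may assume that $u=1$.

The binomial series defines elements $(F/F_1)^{\pm1/2}$ of norm at most $2$. We have $\gamma=\varepsilon(F/F_1)^{1/2}$, where $\varepsilon$ is one of the at most $2^j$ square roots of $1$ in $K_\R$. Fix $\varepsilon$ and change the reference pair once more, to $(F_0,\fp_0)$. Every remaining pair now has the form $(\gamma^2F_0,\gamma\fp_0)$, with
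\begin{equation}\label{gamma}
\gamma\in\fp_0^{-1},\qquad|\gamma|\leq4.
\end{equation}

\medskip\noindent\emph{Step 4: duality.}
It remains to show that \eqref{gamma} has $\ple PX^{j(j-1)/2}/E^{j-1}$ solutions. This is clear for $j=1$, so let $j\geq2$. Let $\Lambda$ be the lattice of polynomials of degree at most $j-2$ in the ideal $\fm_0$ corresponding to $\fp_0$. The functional
\[
\phi_\gamma(h)=\Tr\bigl(\gamma h(\eta)/g'(\eta)\bigr)
\]
is integral on $\Lambda$, because $h(\eta)\in\fp_0\fj^{j-2}$. The kernel of $\gamma\mapsto\phi_\gamma$ on $K$ is $\Q$, and $\Q\cap\fp_0^{-1}=\Z$. So each functional comes from $O(1)$ solutions.

For $0\leq k<j$, the residue theorem gives
\[
\phi_{\tau^k}(h)=-\frac1{2\pi i}\oint_{|x/X-c|=1/(4n)}\frac{h(x)\,dx}{(x/X-c)^kg(x)}.
\]
On this circle $|g(x)|\geq(16n)^{-j}E$. Hence $|\phi_\gamma(h)|\leq n^{O(n)}X\|h\|/E$. By Minkowski's second theorem, $\Lambda$ has independent elements $h_1,\ldots,h_{j-1}$ with $\prod\|h_i\|\leq2PX^{(j-1)(j-2)/2}$. By \eqref{gap}, each has $X\|h_i\|/E\geq1$. The number of functionals is thus
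\[
\ple\prod_i\frac{X\|h_i\|}E\leq\frac{2PX^{j(j-1)/2}}{E^{j-1}}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{tail}}

We first prove Proposition~\ref{large}. By Lemma~\ref{traces}, we need only consider adjoints with $\MM(g)<X^{0.9645n}$. At a cost $\ple1$, fix $j=\deg g$ and ranges $X^e\leq\MM(g)<2X^e$ and $P\leq p<2P$, where $1\leq e<0.9645n$. Lemmas~\ref{torsion} and~\ref{residues} give $\ple X^{(n+3)e}/P$ triples $(g,f(\eta),\fm)$.

Two polynomials with the same triple differ by some $gh\in\fm^2$. As $g'\notin\fm$, we have $h\in\fm$, and \eqref{divide} gives $\|h\|\leq2n^nX^{n-e}$. By \eqref{gap}, $h$ is determined once its coefficient of $x^i$ is confined to an interval of length less than $X^{e-i}/n$ for each $i$. The number of $h$ is therefore
\[
\ple\prod_{0\leq i<n}\max\bigl(1,X^{n-e-\max(i,e)}\bigr).
\]
If $e<n/2$, this product is $v(n-e)/v(e)\leq X^{N-ne}$, and we obtain $\ple X^{N+3n}/P$ polynomials. If $e\geq n/2$, the product is $1$, and by \eqref{plarge} we obtain
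\[
\ple X^{(n+3)e-e^2/2}\leq X^{N+3n-(n-e)^2/2}
\]
polynomials. Since $0.0355^2/2>1/1600$, both counts are $\ple X^{N+3n-n^2/1600}$. For $n\geq10^4$ this exponent is at most $N-0.000325n^2$, and Proposition~\ref{large} follows.

Now let $f\in\W_m$ be irreducible, with $m>M$. Either $m$ has a prime factor greater than $M$, or it has a divisor in $(M,M^2]$. As $M^2\leq X^{n^2/1600}$, Proposition~\ref{moderate} or Proposition~\ref{large} counts $f$. This proves Theorem~\ref{tail}. \qed

\begin{remark}\label{lower}
For $2\leq M\leq X^{n^2/4000}$, the count in Theorem~\ref{tail} is $\gg_nX^N/(M\log X)$. Indeed, let $p\in(M,2M]$ be prime. By \S2.3, at most $p^{0.53}$ pairs $(p,r)$ are unbalanced, and none is unless $p\geq X^{n/4}$. For a balanced pair, the argument of Lemma~\ref{balanced}, applied to $4\Lambda$, gives $\gg_nX^N/p^3$ elements of $\V(X)\cap(p,x-r)^2$ that are Eisenstein at $2$. Each polynomial arises from $O_n(\log X/\log M)$ pairs.
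\end{remark}

\section{Proof of the main theorems}

In this section $n\geq10^4$ is fixed, and implied constants may depend on $n$, $\epsilon$, and $w$. Put $\kappa=1$ for squarefree discriminants and $\kappa=2$ for maximality. Let $\Phi_p$ be the indicator function of the relevant condition at $p$, which depends only on $f$ modulo $p^2$, and let $\Phi=\prod\Phi_p$.

\subsection{The local conditions}

Let $Y\subset\mathbb A^n_\Z$ be the closed locus of monic polynomials divisible, over an algebraic closure, by the cube of a linear polynomial or the square of a quadratic. For odd $p$, we have $p^2\mid\Delta(f)$ if and only if $f\in\W_p$ or $f\bmod p\in Y$ \cite[\S1 and Proposition~2.2]{BSW}. By Dedekind's criterion, $f$ is nonmaximal at $p$ if and only if $f\in(p,u)^2$ for some monic $u$ that is irreducible modulo $p$.

Fix a large $p_0\geq n$. We write
\[
1-\Phi_p=\sum_{r\bmod p}\nu_{p,r}+\psi_p
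\]
as follows. For $p\leq p_0$, put $\nu_{p,r}=0$ and $q_p=p^2$. For $p>p_0$, put $q_p=p^\kappa$, and let $\nu_{p,r}$ be the indicator of $(p,x-r)^2$, multiplied when $\kappa=1$ by the indicator of $f\bmod p\notin Y$. Then $\psi_p$ is bounded and has period $q_p$. For $p>p_0$ and $\kappa=1$, it is the indicator of $Y$. For $p>p_0$ and $\kappa=2$, it vanishes unless the irreducible $u$ with $f\in(p,u)^2$ have total degree at least $2$, which forces $f\bmod p\in Y$. Extend $\nu_{m,r}$, $\psi_d$, and $q_d$ multiplicatively.

\begin{lemma}\label{local}
Let $f$ be a monic integer polynomial of degree $n$, and let $\ell\in\Z[x]$ be nonzero of degree at most $1$.
\begin{enumerate}
\item[(a)] If $\ell$ is coprime to $f$ in $\Q[x]$, the plane $f+\ell\,\C[x]_{\leq1}$ meets $Y$ in $O(1)$ points.
\item[(b)] The support of $\psi_p$ meets $f+\Z[x]_{\leq1}$ in $O(1)$ classes modulo $q_p$.
\item[(c)] If $\ell\not\equiv0\pmod p$, then $f+t\ell^2$ reduces into $Y$ for $O(1)$ values of $t$ modulo $p$, and lies in the support of $\psi_p$ for $O(1)$ values of $t$ modulo $q_p$.
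\end{enumerate}
\end{lemma}

\begin{proof}
The points in (a) correspond to inflectional tangents and bitangents of the graph of $f/\ell$. These are singular points of the dual curve, which has bounded degree.

For (b) and (c), we may assume that $p>p_0$. By (a) with $\ell=1$, the projection $Y\to\mathbb A^{n-2}$ is quasi-finite over $\Q$. So it has boundedly finite fibres in all characteristics $p>p_0$, if $p_0$ is large enough. This gives (b) for $\kappa=1$. When $\kappa=2$, a condition $f_1+pL\in(p,u)^2$ determines $L$ modulo $(p,u)$. If $L$ is linear and the $u$ have total degree at least $2$, this determines $L$ modulo $p$.

In (c), a multiple root of $f+t\ell^2$ that is not a root of $\ell$ is one of the $O(1)$ critical points of $f/\ell^2$, and it determines $t$ modulo $p$. A triple root at the root of $\ell$ also determines $t$. When $\kappa=2$, one of the $u$ is coprime to $\ell$, and so determines the lift of $t$ modulo $p^2$.
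\end{proof}

\subsection{Proof of the estimate in Theorem~\ref{sharp}}

We prove, for arbitrary intervals $I_i\subset(-X^i,X^i)$, that
\begin{equation}\label{box}
\sum_{f:\ a_i\in I_i}\Phi(f)=|I_{n-1}||I_n|\sum_{a\in I_1\times\cdots\times I_{n-2}}\fS(a)+O(X^{N-n+1+\epsilon}).
\end{equation}
When $\Delta(f)\neq0$, we have
\begin{equation}\label{sieve}
\Phi(f)=\sum_{m,d}\mu(md)\sum_{r\bmod m}\nu_{m,r}(f)\psi_d(f),
\end{equation}
and the absolute values of the terms sum to $O(X^\epsilon)$. Put $Z=X^{n-1}$. We truncate \eqref{sieve} to $mq_d\leq Z$. By a \emph{fibre} we mean the set of $f$ with given $a_1,\ldots,a_{n-3}$. There are $O(X^N/Z^3)$ fibres, so an error of $O(Z^2X^\epsilon)$ on each is acceptable.

\medskip\noindent\emph{The lattices.}
For $m\leq Z$, take a reduced basis $\ell_1,\ell_2$ of the polynomials of degree at most $1$ in $(m,x-r)$. Write $\rho=\|\ell_1\|$, so that $\rho\leq\|\ell_2\|\asymp Xm/\rho$. Note that $\ell_1$ is nonzero modulo every $p\nmid m$. The lattice $\Lambda$ of polynomials of degree at most $2$ in $(m,x-r)^2$ has basis $\ell_1^2,\ell_1\ell_2,\ell_2^2$. The product of their norms is $\asymp(Xm)^3$. So this basis is reduced up to constants, and the successive minima of $\Lambda$ are comparable to
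\[
\rho^2,\qquad Xm,\qquad(Xm/\rho)^2.
\]
A given $\ell_1=bx-b'$ with $b\neq0$ arises from at most $c=\gcd(b,m)$ values of $r$, and only if $c\mid b'$. Hence
\begin{equation}\label{rho}
\sum_{r:\ \deg\ell_1=1}\rho^{-2}\ll\sum_{c\mid m}\frac1c\sum_{1\leq b\leq m}\sum_{b'\in\Z}\max(bX,|b'|)^{-2}\ll X^{\epsilon-1}.
\end{equation}
If $\ell_1$ is constant, then $\rho=m$.

\medskip\noindent\emph{The truncated sum.}
Let $\theta_{m,r,d}(a)$ be the mean of $\nu_{m,r}\psi_d$ over $(a_{n-1},a_n)$. On each fibre, we compare the sum of $\nu_{m,r}\psi_d$ with $|I_{n-1}||I_n|\sum_{a_{n-2}}\theta_{m,r,d}(a)$.

Suppose that $\deg\ell_1=1$. By Lemma~\ref{local}(b), and by (c) with $\ell=x-r$, the function $\nu_{m,r}\psi_d$ is a linear combination of indicators of cosets of sublattices $\Gamma\subset q_d\Lambda$. Its coefficients have total absolute value $O(q_dX^\epsilon)$. If $\Gamma$ has successive minima $b_1,b_2,b_3$, the number of points of a coset in our box is the volume divided by $\det\Gamma$, with error
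\[
O\Bigl(1+\frac{X^n}{b_1}+\frac{X^{2n}}{b_1b_2}\Bigr)=O\Bigl(\frac{X^{2n-1}}{q_d^2m\rho^2}\Bigr).
\]
Here we used $q_dXm\leq X^n$. The coefficients of $x^2$ in $\Gamma$ form a group $k\Z$ with $kX^2\leq b_3$. So replacing the volume by the sum over the slices with fixed $a_{n-2}$ costs $O(X^{2n-1}k/\det\Gamma)=O(X^{2n}/(b_1b_2))$, which is no larger. By \eqref{rho}, these errors sum to $O(Z^2X^\epsilon)$ over $m,r,d$.

If $\ell_1$ is constant, fix $a_{n-2}$ as well. We then have $O(X^\epsilon)$ cosets of $q_d\langle\ell_1^2,\ell_1\ell_2\rangle$, each counted with error $O(X^n/(q_dm^2))$. The sum over $m,r,d$, and $a_{n-2}$ is again $O(Z^2X^\epsilon)$.

Finally, Lemma~\ref{local}(b) gives $\sum_r|\theta_{m,r,d}(a)|\ll(mq_d)^{\epsilon-2}$. The truncated sum of the $\mu(md)\theta_{m,r,d}(a)$ is therefore $\fS(a)+O(Z^{\epsilon-1})$. This yields the right side of \eqref{box}.

\medskip\noindent\emph{The error of truncation.}
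The monic factors of $f\in\V(X)$ have height $O(X)$. It follows that $O(X^N/Z)$ such $f$ are reducible, and $O(X^N/Z^2)$ have $\Delta(f)=0$. On the latter, $\Phi$ vanishes and the truncated sum is $O(ZX^\epsilon)$. Both classes contribute acceptably. It remains to count the irreducible $f$ for which some term with $mq_d>Z$ is nonzero. Theorem~\ref{tail}, with $M=Z$, handles those with $m>Z$.

Fix $m\leq Z$, a residue $r$, and a fibre. The relevant $f$ lie on $O(1+X^n\rho^2/(Xm)^2)$ planes
\[
f_0+t_1\ell_1^2+t_2\ell_1\ell_2,\qquad t_1\ll T_1:=X^n/\rho^2,\quad t_2\ll T_2:=Z/m,
\]
with $f_0\in\V(X)$ irreducible. Note that $1\leq T_2\ll T_1$. We apply Ekedahl's argument on each plane. By Lemma~\ref{local}(a), for all but $O(1)$ values of $t_2$, the line with parameter $t_1$ misses $Y(\C)$. On such a line, two bounded integer combinations of the equations of $Y$ have no common zero. Eliminating $t_1$ gives a nonzero integer of size $X^{O(1)}$ divisible by every prime $p>p_0$ dividing $d$. So there are $O(X^\epsilon)$ possible $d$. For each, Lemma~\ref{local}(c) confines $t_1$ to $O(X^\epsilon)$ classes modulo $q_d>T_2$.

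Each plane thus contributes $O(T_1X^\epsilon)$ polynomials. By \eqref{rho}, the total on a fibre is
\[
\ll X^\epsilon\sum_{m\leq Z}\ \sum_{r\bmod m}\Bigl(\frac{X^n}{\rho^2}+\frac{Z^2}{m^2}\Bigr)\ll Z^2X^{2\epsilon}.
\]
This proves \eqref{box}. \qed

\subsection{Conditional local densities}

Let $s_{p,j}(a_1,\ldots,a_j)$ be the mean of $\Phi_p$ over $a_{j+1},\ldots,a_n\in\Z_p$, and put $\fS_j=\prod_ps_{p,j}$. Then $\fS_{n-2}=\fS$, while $\fS_0$ is $\lambda_n$ or $\zeta(2)^{-1}$. Put $j_0=n-8$ if $\kappa=1$, and $j_0=n-2$ if $\kappa=2$.

\begin{lemma}\label{conditional}
Let $p>p_0$. Then $s_{p,1}=s_{p,0}$. For $2\leq j\leq j_0$, there are $\alpha\in\{1,2\}$ and $\beta$, independent of $p$, such that $s_{p,j}$ has period $p^\alpha$ and
\[
s_{p,j}=s_{p,0}+O(p^{-\beta}),\qquad j(\beta-1)\geq\alpha n.
\]
If $\kappa=1$, then $s_{p,n-2}$ has period $p$, and its nontrivial normalized Fourier coefficients in the variables $a_{n-7},\ldots,a_{n-2}$ are $O(p^{-3})$.
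\end{lemma}

\begin{proof}
The first assertion follows by translating $x$. For the second, it suffices to approximate $s_{p,j}$ by any constant, since its mean is $s_{p,0}$.

Let $\kappa=2$. Then $\Phi_p=\sum_u\mu(u)1_{(p,u)^2}$, over squarefree monic $u\in\F_p[x]$ of degree at most $n/2$. A term with $2\deg u\leq n-j$ has constant conditional mean. The other terms require $f\bmod p\in Y$, which has conditional probability $O(p^{-2})$. Given $f\bmod p$, there are $O(1)$ polynomials $u$ with $u^2\mid f$. For each, the proportion of lifts in $(p,u)^2$ is at most $p^{-\min(\deg u,n-j)}$, with equality if $\deg u\leq n-j$. We may therefore take $\beta=2+\max(2,(n-j)/2)$, with $\alpha=1$ for $j\leq n/2$ and $\alpha=2$ otherwise.

Let $\kappa=1$. Averaging over the lifts of $a_n$ replaces $\Phi_p$ by a function $\bar\Phi$ on monic polynomials over $\F_p$. It equals $1$ on squarefree polynomials, $0$ on $Y$, and $1-1/p$ elsewhere. So we may take $\alpha=1$.

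Suppose that $j\leq n/2$. We detect the first $j$ coefficients by the characters $\chi$ of $(1+y\F_p[y])/(y^{j+1})$, setting $\chi(f)=\chi(y^{\deg f}f(1/y))$. We have
\[
\sum_f\bar\Phi(f)\chi(f)T^{\deg f}=\frac{L(T,\chi)}{L(T^2,\chi^2)}\Bigl(1+\Bigl(1-\frac1p\Bigr)\sum_{r\in\F_p}\frac{\chi(x-r)^2T^2}{1+\chi(x-r)T}\Bigr).
\]
If $\chi\neq1$, then $\chi^2\neq1$. By Weil's theorem, $L(T,\chi)$ and $L(T,\chi^2)$ are then polynomials of degree less than $j$, with inverse roots of size at most $\sqrt p$. Cauchy's estimate on $|T|=p^{-1/4}/2$ bounds the coefficient of $T^n$ by $O(p^{(n+j+1)/4})$. Summing over the $p^j$ characters and dividing by $p^n$ gives $\beta=(3n-5j-1)/4$, which suffices.

For the remaining assertions, fix $a_1,\ldots,a_{n-8}$, and write
\[
1-\bar\Phi(f)=\frac1p\sum_r1_{(x-r)^2\mid f}+\sum_r1_{(x-r)^3\mid f}+\sum_u1_{u^2\mid f}+\mathcal E(f),
\]
where $u$ runs over squarefree monic quadratics. The remainder $\mathcal E$ is bounded, vanishes off $Y$, and is $O(1/p)$ unless $\deg\gcd(f,f')\geq3$. In that case $f$ is divisible over $\bar\F_p$ by some $(x-r)^4$, some $(x-r)^3(x-r')^2$, or the square of a cubic. These conditions have codimension $3$ in the eight free coefficients. So $|\mathcal E|$ has mean $O(p^{-3})$. The three sums have constant mean, which gives $\beta=3$ for $n/2<j\leq n-8$.

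Now fix a nontrivial character of $\F_p[x]_{<8}$. For $\deg h\leq4$, the corresponding Fourier coefficient of $1_{h\mid f}$ has size $p^{-\deg h}$ if the character kills the multiples of $h$, and is zero otherwise. The first case cannot occur for two coprime $h$. So at most one $r$ contributes to each of the first two sums, and $O(p)$ quadratics contribute to the third. The total is $O(p^{-3})$.
\end{proof}

\subsection{Proof of Theorem~\ref{smooth}, and sharpness of Theorem~\ref{sharp}}

After rescaling $X$, we may assume that $w$ is supported in $(-1,1)^n$. Let $W$ be the integral of $w$ over its last two variables. Partial summation in \eqref{box} gives
\[
\sum_fw_X(f)\Phi(f)=X^{2n-1}\sum_aW(a_1/X,\ldots,a_{n-2}/X^{n-2})\fS(a)+O(X^{N-n+1+\epsilon}).
\]
With $\fS_0$ in place of $\fS(a)$, Poisson summation gives the desired main term. We estimate the difference, relative to $X^N$, by telescoping:
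\[
\fS_j-\fS_{j-1}=\sum_{m>1}\ \prod_{p\mid m}(s_{p,j}-s_{p,j-1})\prod_{p\nmid m}s_{p,j-1}.
\]
The second product lies in $[0,1]$ and is independent of $a_j$. The first has mean zero in $a_j$. For $2\leq j\leq j_0$, it has period $O(m^\alpha)$ and size $O(m^{\epsilon-\beta})$. Poisson summation in $a_j$ makes the terms with $m^\alpha\leq X^{j-\epsilon}$ negligible, and by Lemma~\ref{conditional} the others total $O(X^{-n+O(\epsilon)})$. For $j=1$ only bounded $m$ occur, and these are negligible.

When $\kappa=1$, we expand $\fS_{n-2}-\fS_{n-8}$ in the same way. The term indexed by $m$ is $O(m^{\epsilon-2})$, so $m>X^n$ contributes $O(X^{-n+O(\epsilon)})$. For $m\leq X^n$, apply Poisson summation in $a_{n-7},\ldots,a_{n-2}$. The zero frequency vanishes, and the others are negligible unless $m\geq X^{n-8}$. In that range only $O(X^{48})$ frequencies matter, each with coefficient $O(m^{\epsilon-3})$. They contribute $O(X^{-n})$. This proves Theorem~\ref{smooth}.

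Finally, take a nonzero $w\geq0$ supported where $H(f)=|a_{n-1}|^{1/(n-1)}\in(1,2)$. Theorem~\ref{smooth} gives $\gg X^N$ polynomials with $\Phi(f)=1$ and $H(f)=|a_{n-1}|^{1/(n-1)}\in(X,2X)$. They have $O(X^{n-1})$ distinct heights, each taken $O(X^{N-n+1})$ times. So the counting function of Theorem~\ref{sharp} has $\gg X^{n-1}$ jumps of size $\gg X^{N-n+1}$ in $(X,2X)$. Its main term has only $O(X^{n-2})$ discontinuities there, so the exponent cannot be lowered. \qed

\section{Polynomials of growing degree}

We now prove Theorem~\ref{uniform}. The degrees $n<10^4$ are covered by \cite[(4)]{BSW}. So assume that $n\geq10^4$ and $X\geq n^C$; implied constants are again absolute.

Put $z=\frac18\log X$. Since $\prod_{p\leq z}p^2\leq X^{1/2}$, a random $f\in\V(X)$ is equidistributed modulo this product up to total variation $O(X^{-1/2})$. The conditions at the primes $p\leq z$ therefore hold with probability $\fS_0+O(1/z)$. If a condition fails at some $p>z$, then $f$ is reducible, or is irreducible and lies in $\W_p$, or satisfies $f\bmod p\in Y$. We show that each event has probability $O(1/z)$. For the second, this is Theorem~\ref{tail}.

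Suppose that $f=gh$ with $g$ monic of degree $1\leq k\leq n/2$. Then \eqref{mahler} and \eqref{divide} give $\|g\|\leq n^{O(k)}X^k$ and $\|h\|\leq n^kX^{n-k}$. There are at most $n^{O(kn)}X^{N-k(n-k)}\leq X^{N-kn/3}$ such products, which is acceptable.

For $z<p\leq X$, each class modulo $p$ has probability $O(p^{-n})$, and $\#Y(\F_p)\leq(1-\lambda_n(p))p^n\ll p^{n-2}$. These primes contribute $O(1/z)$.

For $p>X$, the condition $f\bmod p\in Y$ implies that $p^2$ divides both $\Delta(f)$ and $\Delta(f+p)$. Hence $p$ divides
\[
D(a_1,\ldots,a_{n-1})=\Res_{a_n}(\Delta,\partial\Delta/\partial a_n).
\]
This polynomial has degree $O(n^2)$, and it is nonzero, as one sees from $x^n+x+a_n$. So it vanishes with probability $O(n^2/X)$. A nonzero value has size at most $X^{O(n^3)}$, and thus has $O(n^3\log X)$ prime factors. Each factor $p>X$ leaves at most $n$ classes for $a_n$ modulo $p$, because $\Delta$ has leading term $\pm n^na_n^{n-1}$. The total probability is $O(n^4X^{-1}\log X)=O(1/z)$. This proves Theorem~\ref{uniform}, with $c=1/C$. \qed

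\begin{thebibliography}{99}
\bibitem{And} T.~Anderson, A.~Gafni, K.~Hughes, R.~Lemke Oliver, D.~Lowry-Duda, F.~Thorne, J.~Wang, and R.~Zhang, Improved bounds on number fields of small degree, arXiv:2204.01651.
\bibitem{Ban} W.~Banaszczyk, New bounds in some transference theorems in the geometry of numbers, \emph{Math. Ann.} \textbf{296} (1993).
\bibitem{geo} M.~Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials, arXiv:1402.0031.
\bibitem{BSW} M.~Bhargava, A.~Shankar, and X.~Wang, Squarefree values of polynomial discriminants I, \emph{Invent. Math.} \textbf{228} (2022), 1037--1073.
\bibitem{BSW2} M.~Bhargava, A.~Shankar, and X.~Wang, An improvement on Schmidt's bound on the number of number fields of bounded discriminant and small degree, \emph{Forum Math. Sigma} \textbf{10} (2022), e86.
\bibitem{Ek} T.~Ekedahl, An infinite version of the Chinese remainder theorem, \emph{Comment. Math. Univ. St. Paul.} \textbf{40} (1991).
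\bibitem{EV} J.~Ellenberg and A.~Venkatesh, The number of extensions of a number field with fixed degree and bounded discriminant, \emph{Ann. of Math.} \textbf{163} (2006).
\bibitem{HSV} W.~Ho, A.~Shankar, and I.~Varma, Odd degree number fields with odd class number, \emph{Duke Math. J.} \textbf{167} (2018).
\bibitem{LT} R.~Lemke Oliver and F.~Thorne, Upper bounds on number fields of given degree and bounded discriminant, \emph{Duke Math. J.} \textbf{171} (2022).
\bibitem{Mahler} K.~Mahler, On the zeros of the derivative of a polynomial, \emph{Proc. Roy. Soc. London Ser. A} \textbf{264} (1961).
\bibitem{Patil} G.~D.~Patil, On the Ekedahl sieve for the singular locus of the discriminant polynomial, arXiv:2606.10523.
\bibitem{Simon} D.~Simon, La classe invariante d'une forme binaire, \emph{C. R. Math. Acad. Sci. Paris} \textbf{336} (2003).
\bibitem{Wood1} M.~M.~Wood, Rings and ideals parameterized by binary $n$-ic forms, \emph{J. London Math. Soc.} \textbf{83} (2011).
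\bibitem{Wood2} M.~M.~Wood, Parametrization of ideal classes in rings associated to binary forms, \emph{J. reine angew. Math.} \textbf{689} (2014).
\end{thebibliography}

\end{document}
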